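\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Bend-and-Break without loss of slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a $K_X$-negative curve on a smooth projective variety $X$ in any characteristic, and let $H$ be nef. We show that every point of $C$ lies on a connected rational curve $R$ with $0<-K_X\cdot R\le \dim X+1$ whose slope $H\cdot R/(-K_X\cdot R)$ is at most that of $C$. This sharpens the Bend-and-Break bound of Jovinelly, Lehmann and Riedl and gives a pointwise form of Mori's cone theorem. We also extend their bound to rational curves that sweep out a locus of prescribed dimension.
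\end{abstract}

\maketitle

\section{Introduction}

Bend-and-Break \cite{Mori79} produces rational curves from a $K_X$-negative curve $C$ on a smooth projective $n$-fold $X$, and there are two classical ways to control them. Fix a nef divisor $H$ and call $H\cdot C/(-K_X\cdot C)$ the \emph{slope} of $C$. The cone theorem \cite{Mori82} gives a rational curve of anticanonical degree at most $n+1$ whose slope is at most that of $C$, but it does not say where this curve is. The theorem of Miyaoka and Mori \cite{MM86}, in the optimal form due to Jovinelly, Lehmann and Riedl \cite[Theorem 1.1]{JLR25}, gives a rational curve $R$ through any chosen point of $C$ with
\begin{equation}\label{eq:jlr}
H\cdot R\le (n+1)\frac{H\cdot C}{-K_X\cdot C},
\end{equation}
but it gives no lower bound for $-K_X\cdot R$. We prove that one can control the location, the degree and the slope at the same time.

A \emph{connected rational curve} is the image cycle of a non-constant stable map of genus $0$. For such a curve $R$, let $W(R)\subset X\times X$ be the closed set of pairs of points that lie on a connected rational curve numerically equivalent to $R$. Let $W_x(R)\subset X$ be its fiber over $x$.

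\begin{theorem}\label{theo:slope}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of any characteristic, let $H$ be a nef $\mathbb{R}$-divisor, and let $C\subset X$ be an irreducible curve with $K_X\cdot C<0$. Every closed point $x\in C$ lies on a connected rational curve $R$ such that
\[
0<-K_X\cdot R\le n+1\qquad\text{and}\qquad \frac{H\cdot R}{-K_X\cdot R}\le\frac{H\cdot C}{-K_X\cdot C}.
\]
Moreover, $R$ can be chosen so that
\begin{equation}\label{eq:dim}
\dim_{(x,z)}W(R)\ge -K_X\cdot R+n-1\qquad\text{for some }z\in W_x(R).
\end{equation}
\end{theorem}

Thus the constant $n+1$ in \eqref{eq:jlr} can be replaced by the anticanonical degree of $R$ itself. A component of $R$ through $x$ satisfies \eqref{eq:jlr}. In \cite{JLR25} the variety is only assumed to be smooth along $C$; in characteristic $0$ that statement follows from Theorem \ref{theo:slope} by passing to a resolution.

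Inequality \eqref{eq:dim} is the estimate behind the Ionescu--Wi\'sniewski inequality for extremal rays \cite{Ionescu86,Wisniewski91}, here without any extremality hypothesis. It gives $-K_X\cdot R\le\dim W_x(R)+1$. It also lowers the constant in \eqref{eq:jlr} to $n$ when $X$ is not rationally chain connected, and to $n-1$ when $X$ is not uniruled. The values $n+1$, $n$ and $n-1$ are attained by $\PP^n$, by the product of $\PP^{n-1}$ with an elliptic curve, and by the blow-up of an abelian variety at a point. Reducible curves must be allowed, even at a general point of a Fano threefold.

\begin{example}
Let $X$ be the blow-up of the vertex of the cone over the Veronese surface, with exceptional plane $E$, and let $H$ be the pullback of the hyperplane class. A ruling $f$ and a line $e\subset E$ have $H$-degrees $1,0$ and anticanonical degrees $2,1$. Any $x\notin E$ lies on a conic $C\equiv 2f+e$, which has slope $2/5$. An irreducible curve through $x$ has class $af+be$ with $a\ge 2b\ge0$. If its anticanonical degree is at most $4$, then $b=0$ and its slope is $1/2$. The reducible curve $f+e$ has slope $1/3$.
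\end{example}

Two recent works are close to Theorem \ref{theo:slope}. In characteristic $0$, \cite[Theorem 3.1]{JLR26} breaks a rational curve off a dominant family of genus $g$ curves while losing at most $gn$ in anticanonical degree. This nearly preserves the slope, but it requires a dominant family and the resulting curve has large degree. Li, Sun, Wang and Zhou extend \eqref{eq:jlr} to compact K\"ahler pairs, and they control both degree and slope on the null locus of the adjoint class at the nef threshold \cite[Theorem 1.5 and Corollary 1.6]{LSWZ26}. We owe to their paper the idea of minimizing the area of a disc while controlling a logarithmically weighted degree.

Our proof works with maps from a curve with boundary over a non-archimedean field. The main step (``Bend-and-Peel'', Lemma \ref{lem:peel}) shows that if the anticanonical degree is large, then such a map can be deformed until part of its degree approaches the boundary, where it can be cut off. The marked point stays over $x$ throughout, and a single extra equation keeps the weighted degree fixed. This equation accounts for the $1$ in $n+1$.

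\subsection{The cone theorem at a point}
Letting $H$ vary in Theorem \ref{theo:slope} gives the following statement. Letting $x$ vary as well recovers Mori's cone theorem with its length bound.

\begin{theorem}\label{theo:cone}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field and let $x\in X$ be a closed point. The class of every irreducible curve through $x$ lies in
\[
\NE(X)_{K_X\ge0}+\sum_R\mathbb{R}_{\ge0}[R],
\]
where $R$ runs over the connected rational curves through $x$ with $0<-K_X\cdot R\le n+1$.
\end{theorem}

The proofs of Theorems \ref{theo:slope} and \ref{theo:cone} use the smoothness of all of $X$. We do not know whether they hold for log canonical pairs.

\subsection{Sweeping out subvarieties}
Under the exact hypotheses of \cite{JLR25} we extend \eqref{eq:jlr} in a second direction. Let $\mu_1\ge\dots\ge\mu_n$ be the Harder--Narasimhan slopes, repeated according to rank, of the pullback of $T_X$ to the normalization of $C$. In characteristic $p$ we use instead $p^{-e}$ times the slopes of its $e$-th Frobenius pullback; these are independent of $e\gg0$ by \cite[Theorem 2.7]{Langer04}. In both cases $\sum\mu_i=-K_X\cdot C$.

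\begin{theorem}\label{theo:sweep}
Let $X$ be a projective variety of dimension $n$ over an algebraically closed field, let $H$ be a nef $\mathbb{R}$-Cartier divisor, and let $C$ be an irreducible complete curve in the smooth locus of $X$. Suppose that $1\le\ell\le n$ and $\mu_\ell+\dots+\mu_n>0$. Every closed point $x\in C$ lies on a connected rational curve $R$ with $\dim W_x(R)\ge\ell$ and
\[
H\cdot R\le \max_{0\le j<\ell}\ \frac{n+\ell-2j}{\mu_{j+1}+\dots+\mu_n}\,(H\cdot C).
\]
\end{theorem}

The case $\ell=1$ is \cite[Theorem 1.1]{JLR25}, and for $\ell=n$ the bound is $2(H\cdot C)/\mu_n$. The bound is attained for all $n$ and $\ell$. Indeed, take $X=\PP^{\ell-1}\times\PP^{n-\ell+1}$ and let $H$ be the hyperplane class of the second factor. Let $C\cong\PP^1$ map to the second factor as a rational normal curve, and to the first as a high degree cover of one. The bound is then $1$, while $H\cdot R=0$ forces $\dim W_x(R)<\ell$.

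\section{Breaking curves: preserving the slope}

This section proves Bend-and-Peel and deduces Theorems \ref{theo:slope} and \ref{theo:cone}. Let $X$ be a smooth projective $n$-fold over an algebraically closed field $k$. Let $\KK$ be the field of Hahn series over $k$ with real exponents. It is algebraically closed and spherically complete, with residue field $k$ and value group $\mathbb{R}_{>0}$. We write $X^{\an}$ for the Berkovich space of $X_\KK$. The constant model gives a reduction map $X^{\an}\to X$, under which the preimage of a closed point is open.

Let $C$ be a smooth projective curve of genus $g$ over $k$ with distinct points $q,\infty$, and suppose that $h\in k(C)$ has divisor $m(q-\infty)$ for some $m>0$. For $r>0$ define affinoid domains in $C^{\an}$ by
\[
\Omega_r=\{|h|\le r\},\qquad \Gamma_r=\{|h|=r\},\qquad \Delta_r=\{|h|\ge r\}.
\]
If $r<1$, then $\Omega_r$ is a closed disc about $q$, with a coordinate $u$ such that $|h|=|u|^m$. If $r>1$, then $\Delta_r$ is a closed disc about $\infty$, with a coordinate $w$ such that $|h|=|w|^{-m}$. In either case $\Gamma_r$ is the bounding circle of this disc.

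Let $s:\Omega_r\to X^{\an}$ be a morphism. A \emph{jump} of $s$ is a point $v\in\Omega_r$ such that $s(v)$ does not reduce to a closed point, and its \emph{radius} is $|h(v)|$. By \cite{BL85,BL93}, $s$ extends to a semistable formal model of $\Omega_r$. The jumps correspond to the components of the special fiber that are not contracted in $X$. So there are finitely many jumps, and each jump $v$ determines a non-zero effective $1$-cycle $R_v$ on $X$, the pushforward of the completed component. The reduction of $s$ is constant on every connected set that contains no jump. We define two classes in $N_1(X)_{\mathbb{R}}$:
\[
\beta(s,r)=\sum_{|h(v)|<r}[R_v],\qquad T(s,r)=\sum_{|h(v)|<r}\log\frac{r}{|h(v)|}\,[R_v].
\]
We use the same notation for restrictions of $s$ to smaller radii. Then $T(s,r)$ is a continuous piecewise linear function of $\log r$ that vanishes for small $r$, and $\beta(s,r)$ is its left derivative.

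We say that $s$ has \emph{constant boundary} if $r\ne1$ and $s$ has no jump of radius $r$. In this case its \emph{class} is $\beta(s,r)$, and its \emph{endpoints} are the pair $(x,z)$ of closed points of $X$ to which $s(q)$ and $s(\Gamma_r)$ reduce. The first part of the next lemma is a form of Nevanlinna's first main theorem.

\begin{lemma}\label{lem:fmt}
Let $s:\Omega_r\to X^{\an}$ have constant boundary, class $\beta$ and endpoints $(x,z)$.
\begin{enumerate}
\item If $D$ is a divisor on $X$ whose support contains neither $x$ nor $z$, then
\[
\deg s^*D=D\cdot\beta\qquad\text{and}\qquad\sum_a\mult_a(s^*D)\log\frac{r}{|h(a)|}=D\cdot T(s,r).
\]
\item If $\Omega_r$ is a disc and $\beta\ne0$, then $\beta$ is the class of a connected rational curve through $x$ and $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give $\OO(D)$ the metric of the constant model and put $\varphi=\log\|s^*1_D\|$. This function vanishes near $q$ and near $\Gamma_r$, so we may extend it by zero to $C^{\an}$. The Poincar\'e--Lelong formula (see \cite{Thuillier05}) gives
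\[
dd^c\varphi=\delta_{s^*D}-\sum_v(D\cdot R_v)\,\delta_v.
\]
The functions $1$ and $\log(r/|h|)$ are harmonic away from $q$ and $\infty$, and hence near the support of $\varphi$. Their integrals against $dd^c\varphi$ therefore vanish, which gives the two formulas.

(2) The special fiber of a semistable model of a disc is a tree of rational curves. Its one affine component is contracted to $z$, and the reduction of $q$ maps to $x$.
\end{proof}

The deformations of $s$ form an infinite-dimensional space. We cut out a finite-dimensional family by a boundary condition of Riemann--Hilbert type, in the spirit of the finite-dimensional models of arc spaces in \cite{Drinfeld02}.

\begin{lemma}[Bend-and-Peel]\label{lem:peel}
Let $r>1$ and let $s:\Omega_r\to X^{\an}$ have constant boundary, class $\beta\ne0$ and endpoints $(x,z)$. Let $W\subset X\times X$ be a closed set that contains the endpoints of every morphism $\Omega_r\to X^{\an}$ with constant boundary and class $\beta$. Suppose that
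\begin{equation}\label{eq:hyp}
-K_X\cdot\beta+n(1-g)\ge\dim_{(x,z)}W+2.
\end{equation}
Then for every $\mathbb{Q}$-divisor $L$ and every $r_0<r$ there is a morphism $s':\Omega_r\to X^{\an}$ such that
\begin{itemize}
\item $s'$ has constant boundary, class $\beta$ and endpoints $(x,z)$;
\item $L\cdot T(s',r)=L\cdot T(s,r)$; and
\item $s'$ has a jump of radius at least $r_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We write $\Omega,\Gamma,\Delta$ for $\Omega_r,\Gamma_r,\Delta_r$, and $|\cdot|_\Gamma$ for the supremum norm on $\Gamma$.

\emph{Step 1: choices.} After scaling $L$, choose finitely many very ample divisors $D_\nu$ that avoid $x$ and $z$, span $N^1(X)_{\mathbb{R}}$, and satisfy $L\sim D_1-D_2$. Put $d_\nu=D_\nu\cdot\beta$ and $E^0_\nu=s^*D_\nu$. By Lemma \ref{lem:fmt}, $\deg E_\nu^0=d_\nu$. Let the functions $1$ and $y_{\nu j}$ form a basis of $H^0(X,\OO(D_\nu))$.

Choose $t_1,\dots,t_n\in H^0(X,\OO(D_1))$ vanishing at $z$ such that $t=(t_1,\dots,t_n)$ is \'etale on an affine open set $U\subset X\setminus\bigcup D_\nu$ containing $x$ and $z$. Suppose that $\xi$ is a point reducing into $U$ and that $\eta$ is a point of the open unit polydisc. There is a unique point $\xi\oplus\eta$ with the same reduction as $\xi$ and with $t(\xi\oplus\eta)=t(\xi)+\eta$. Its coordinates are power series in $\eta$ with coefficients in $\OO(U)$, so it depends analytically on $(\xi,\eta)$.

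Put $e=\dim_{(x,z)}W$. Choose an affine neighborhood $V\subset U\times U$ of $(x,z)$ and functions $f_1,\dots,f_e\in\OO(V)$ whose common zero set meets $W$ exactly in $(x,z)$. Let $\mathcal{V}\subset(X\times X)^{\an}$ be the affinoid of points that reduce into $V$.

Finally, choose $\rho<r$ larger than $1$, than $r_0$, and than the radius of every jump of $s$. Then $s$ reduces to $z$ on the annulus $\rho\le|h|\le r$, so each $E^0_\nu$ lies in $\{|h|<\rho\}$. Choose $\theta<1$ larger than $(\rho/r)^{1/m}$ and than each $|t_i\circ s|_\Gamma$.

\emph{Step 2: an affinoid family of maps.} Let $\Pi$ be the space of the following data:
\begin{itemize}
\item a point $\xi=(\xi_0,\xi_\infty)\in\mathcal{V}$;
\item for each $\nu$, an effective divisor $E_\nu\in\Sym^{d_\nu}\Omega_\rho$;
\item functions $G_1,\dots,G_n\in H^0(C_\KK,\OO((2md_1-1)\infty))$ with $|G_i|_\Gamma\le\theta r^{2d_1}$.
\end{itemize}
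Let $P_\nu$ be the monic polynomial whose roots are the values of $h$ on $E_\nu$, and define $P_\nu^0$ in the same way from $E^0_\nu$. The suitably scaled coefficients of the $P_\nu$, together with the coordinates of the $G_i$ in a suitably scaled orthogonal basis, define a finite morphism
\begin{equation}\label{eq:finite}
\Pi\longrightarrow\mathcal{V}\times\mathbb{B},
\end{equation}
where $\mathbb{B}$ is a closed unit polydisc. In particular $\Pi$ is affinoid. Set
\[
\delta_i=\frac{G_i}{P_1(h)P_1^0(h)}.
\]
This function is analytic on $\Delta$, vanishes at $\infty$, and satisfies $|\delta_i|_\Gamma\le\theta$. We therefore obtain a morphism
\[
\sigma=\xi_\infty\oplus(t\circ s+\delta):\ \Pi\times\Gamma\longrightarrow X^{\an}.
\]

Let $Q\subset\Pi$ be defined by the condition that every function $y_{\nu j}\circ\sigma-y_{\nu j}(\xi_0)$ extends to a section of $\OO(E_\nu-q)$ over $\Omega$. To see that $Q$ is a closed analytic subspace, multiply this function by $P_\nu(h)$. The product must first extend analytically to $\Omega$. Since $\OO(\Omega)$ is a closed subspace of the Banach space $\OO(\Gamma)$ of countable type, it has a closed complement with a Schauder basis. So this condition is the vanishing of a sequence of analytic functions on $\Pi$. The extension must then vanish on the effective relative divisor $(\{P_\nu(h)=0\}-E_\nu)+q$. This divisor is finite and flat over $\Pi$, so the second condition is also closed.

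Let $Q^\circ\subset Q$ be the locus where, for each $\nu$, the sections $1$ and $y_{\nu j}\circ\sigma$ generate $\OO(E_\nu)$. It is Zariski open because the $E_\nu$ are finite over $Q$. Over $Q^\circ$ these sections define morphisms from $\Omega$ to a product of projective spaces. They factor through the diagonally embedded $X$, because they do so on $\Gamma$. Thus a $\KK$-point of $Q^\circ$ gives a morphism $s':\Omega\to X^{\an}$ with
\[
s'|_\Gamma=\sigma,\qquad s'^*D_\nu=E_\nu,\qquad q\notin E_\nu,\qquad s'(q)=\xi_0.
\]
It has constant boundary, and its endpoints are the reduction of $\xi$. By Lemma \ref{lem:fmt} it has class $\beta$, and
\begin{equation}\label{eq:T}
L\cdot T(s',r)=(d_1-d_2)\log r-\log\left|\frac{P_1(0)}{P_2(0)}\right|.
\end{equation}
The map $s$ itself is the point of $Q^\circ$ given by $\xi^0=(s(q),z)$, $E_\nu=E_\nu^0$ and $G_i=0$.

\emph{Step 3: the dimension of $Q$.} We claim that the completed local ring of $Q$ at $s$ pro-represents the functor of deformations $s'$ of $s$, over local Artinian $\KK$-algebras, such that
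\begin{equation}\label{eq:RH}
(t\circ s'-t\circ s)|_\Gamma\ \text{ extends analytically over }\Delta.
\end{equation}
An infinitesimal point of $Q$ gives such a deformation, the extension being $t(\xi_\infty)+\delta$. Conversely, given $s'$, put $E_\nu=s'^*D_\nu$ and $\xi_0=s'(q)$. Each $t_i\circ s'-t_i\circ s$ extends to a global section of $\OO(E_1+E_1^0)$ on $C^{\an}$, which is algebraic by GAGA. The values of these sections at $\infty$ determine $\xi_\infty$, since $t$ is \'etale. Subtracting these values and multiplying by $P_1(h)P_1^0(h)$ gives the $G_i$. The two constructions are inverse to each other, which proves the claim.

Let $\mathcal{E}$ be the vector bundle on $C_\KK$ obtained by gluing $s^*T_X$ on $\Omega$ to $\OO^n$ on $\Delta$ by means of $dt$. The \v{C}ech complex of the affinoid cover $\{\Omega,\Delta\}$ identifies $H^0(\mathcal{E})$ and $H^1(\mathcal{E})$ with the kernel and cokernel of
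\[
dt:\ H^0(\Omega,s^*T_X)\longrightarrow\big(\OO(\Gamma)/\OO(\Delta)\big)^n.
\]
Consider a deformation satisfying \eqref{eq:RH} and a small extension of its base with ideal $I$. Since $\Omega$ is affinoid and $X$ is smooth, the deformation lifts as a map, and the lifts form a torsor under $H^0(\Omega,s^*T_X)\otimes I$. The failure of \eqref{eq:RH} for a lift is an element of $(\OO(\Gamma)/\OO(\Delta))^n\otimes I$, and changing the lift changes this element through $dt$. Our functor therefore has tangent space $H^0(\mathcal{E})$ and a complete obstruction theory with values in $H^1(\mathcal{E})$. Hence $\dim_sQ\ge\chi(\mathcal{E})$.

The rational form $dt_1\wedge\dots\wedge dt_n$ on $X$ induces a meromorphic section of $\det\mathcal{E}^\vee$ that is a generator on $\Delta$. The divisor of this form avoids $x$ and $z$, so Lemma \ref{lem:fmt} gives $\deg\mathcal{E}=-K_X\cdot\beta$. By Riemann--Roch and \eqref{eq:hyp},
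\[
\dim_sQ\ge-K_X\cdot\beta+n(1-g)\ge e+2.
\]

\emph{Step 4: reaching the boundary.} Impose on $Q$ the $e+1$ equations
\[
f_i(\xi)=f_i(\xi^0)\quad(1\le i\le e),\qquad P_1(0)P_2^0(0)=P_2(0)P_1^0(0).
\]
Their zero set has an irreducible component $Y$ of positive dimension through $s$, and $Y^\circ=Y\cap Q^\circ$ is Zariski dense in $Y$. Let $s'\in Y^\circ(\KK)$. Its endpoints lie in $W$ and in the zero set of the $f_i$, so they are $(x,z)$. By \eqref{eq:T} we have $L\cdot T(s',r)=L\cdot T(s,r)$. It remains to choose $s'$ with a jump of large radius.

By Noether normalization, $Y$ is finite and surjective over a polydisc of positive dimension, and the image of $Y\setminus Y^\circ$ is a proper analytic subset. So $Y^\circ(\KK)$ has infinite image in the canonical reduction of the affinoid $Y$. A finite morphism of affinoids has finite reduction \cite[Section 6.3]{BGR84}. Apply this to the restriction of \eqref{eq:finite} to $Y$. The reduction of $\xi$ is constant on $Y^\circ(\KK)$, so for some $s'\in Y^\circ(\KK)$ the image in $\mathbb{B}$ has non-zero reduction. This means that
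\begin{equation}\label{eq:boundary}
\text{some }E_\nu\text{ meets }\Gamma_\rho,\qquad\text{or}\qquad|\delta_i|_\Gamma=\theta\text{ for some }i.
\end{equation}

Suppose that $s'$ has no jump of radius at least $\rho$. Then $s'$ reduces to $z$ on the annulus $\rho\le|h|\le r$, so no $E_\nu$ meets this annulus. Hence $\delta_i$ is analytic on the disc $\Delta_\rho$. On the annulus it equals $t_i\circ s'-t_i\circ s-t_i(\xi_\infty)$, so it is bounded by $1$. As $\delta_i(\infty)=0$, the Schwarz lemma gives $|\delta_i|_\Gamma\le(\rho/r)^{1/m}<\theta$. This contradicts \eqref{eq:boundary}.
\end{proof}

We now apply Lemma \ref{lem:peel} to a map of minimal degree.

\begin{proposition}\label{prop:negative}
Let $H$ be a nef $\mathbb{R}$-divisor on $X$ and let $f:C\to X$ be a morphism from a smooth projective curve with $(K_X+H)\cdot f_*C<0$. Every closed point $x\in f(C)$ lies on a connected rational curve $R$ that satisfies $(K_X+H)\cdot R<0$ and \eqref{eq:dim}. In particular $0<-K_X\cdot R\le n+1$.
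\end{proposition}

\begin{proof}
The last assertion follows from the others because $H$ is nef and $\dim W(R)\le2n$. After adding a small ample class, we may assume that $H$ is an ample $\mathbb{Q}$-divisor. Put $L=K_X+H$, let $g$ be the genus of $C$, and put $c=n(g+1)+1$.

Assume first that $k=\overline{\mathbb{F}}_p$. Composing $f$ with a power of Frobenius does not change $g$, so we may assume $L\cdot f_*C<-c$. Choose $q\in f^{-1}(x)$ and any other point $\infty\in C$. The class of $q-\infty$ is torsion, so there is a function $h$ with divisor $m(q-\infty)$. For $s:\Omega_r\to X^{\an}$ define
\[
\tau(s,r)=L\cdot T(s,r)+c\max(\log r,0).
\]
Call $(s,r)$ \emph{negative} if $s(q)$ reduces to $x$ and $\tau(s,r)<0$. Negative pairs exist: the base change $f_\KK$ has a single jump, of radius $1$, so $\tau(f_\KK,r)=(L\cdot f_*C+c)\log r<0$ for $r>1$.

Choose a negative pair $(s,r)$ for which $H\cdot\beta(s,r)$ is minimal. The function $\tau(s,\cdot)$ is continuous, piecewise linear in the logarithm of the radius, and zero for small radii. Decreasing $r$ does not increase $H\cdot\beta(s,r)$. So we may also assume that $s$ has constant boundary and that $\tau(s,\cdot)$ has negative derivative at $r$. Let $\beta$ be the class of $s$ and $(x,z)$ its endpoints. Then $L\cdot\beta<-c$ if $r>1$, and $L\cdot\beta<0$ if $r<1$.

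We claim that for $r_0$ close to $r$ there is no map $s'$ with the three properties in Lemma \ref{lem:peel}. Given such a map, let $r'\in[r_0,r)$ be the largest radius of one of its jumps. Then $H\cdot\beta(s',r')<H\cdot\beta$, and
\[
L\cdot T(s',r')=L\cdot T(s,r)-(L\cdot\beta)\log(r/r').
\]
If $r_0$ is close enough to $r$, then $(s',r')$ is negative, contrary to minimality.

If $r>1$, then $-K_X\cdot\beta\ge c+1$, so \eqref{eq:hyp} holds with $W=X\times X$. This contradicts the claim. Thus $r<1$ and $\Omega_r$ is a disc. By Lemma \ref{lem:fmt}, $\beta$ is the class of a connected rational curve $R$ through $x$ and $z$, and $L\cdot R<0$. Rescale the coordinate $u$ to identify $\Omega_r$ with a disc of radius greater than $1$ in $\PP^1$. This multiplies logarithms of ratios of radii, and hence $T$, by $1/m$. We may now use Lemma \ref{lem:peel} with $g=0$, and by Lemma \ref{lem:fmt} we may take $W=W(R)$. The claim shows that \eqref{eq:hyp} fails, which is exactly \eqref{eq:dim}.

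Now let $k$ be arbitrary. Choose ample divisors $A_i$ that span $N^1(X)_{\mathbb{R}}$ and such that $K_X$ and $H$ are $\mathbb{Q}$-linear combinations of them. Spread out $X$, $f$, a point of $f^{-1}(x)$, and these divisors to a smooth projective family $\mathcal{X}\to S$, where $S$ is integral and of finite type over $\mathbb{Z}$. The geometric fiber over each closed point contains a curve $R$ as above. Since $H\cdot R<n+1$, only finitely many degree vectors $b=(A_i\cdot R)_i$ occur. Each of them determines numbers $K_X\cdot b$ and $L\cdot b<0$.

Let $\mathcal{W}_b\subset\mathcal{X}\times_S\mathcal{X}$ be the image of the proper stack of two-pointed genus $0$ stable maps of degree $b$ \cite{AO01}. Its fiber contains $W(R)$ whenever $R$ has degree $b$, and equals $W(R)$ over $k$. The points of $\mathcal{W}_b$ with first coordinate $x$ at which the fiber over $S$ has dimension at least $-K_X\cdot b+n-1$ form a closed set. The images of these finitely many sets are closed in $S$ and together contain every closed point. One of them therefore contains the generic point, and this gives the required curve over $k$.
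\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:slope}]
Fix an ample divisor $A$ and put $\gamma=[C]/(-K_X\cdot C)$. For $\epsilon>0$ put $\lambda_\epsilon=(H+\epsilon A)\cdot\gamma+\epsilon$. The divisor $K_X+\lambda_\epsilon^{-1}(H+\epsilon A)$ is negative on $C$. Proposition \ref{prop:negative} gives a connected rational curve $R_\epsilon$ through $x$ that satisfies \eqref{eq:dim} and $0<-K_X\cdot R_\epsilon\le n+1$, and whose normalized class $\gamma_\epsilon=[R_\epsilon]/(-K_X\cdot R_\epsilon)$ satisfies
\begin{equation}\label{eq:eps}
(H+\epsilon A)\cdot(\gamma_\epsilon-\gamma)<\epsilon.
\end{equation}
Suppose that $H\cdot\gamma_\epsilon>H\cdot\gamma$ for every $\epsilon$. Then \eqref{eq:eps} gives $A\cdot R_\epsilon<(n+1)(A\cdot\gamma+1)$. So the $R_\epsilon$ lie in finitely many numerical classes, one of which occurs for arbitrarily small $\epsilon$. For this class \eqref{eq:eps} gives $H\cdot\gamma_\epsilon\le H\cdot\gamma$, a contradiction.
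\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cone}]
Let $\mathcal{N}$ be the cone in the statement and let $A$ be ample. The classes $[R]$ are integral and have bounded anticanonical degree, so the points $[R]/(A\cdot R)$ can accumulate only on $K_X^\perp$. Hence $\mathcal{N}$ is the cone over the convex hull of a compact subset of $\{A=1\}$, and so it is closed.

Suppose that $C$ passes through $x$ and $[C]\notin\mathcal{N}$. Then there is a class $L$ that is positive on $\mathcal{N}\setminus\{0\}$ and negative on $C$. It lies in the interior of the dual of $\NE(X)_{K_X\ge0}$, so $L=aK_X+H$ with $a\ge0$ and $H$ nef. Since $L\cdot C<0$ we have $a>0$. Proposition \ref{prop:negative}, applied to $H/a$, gives a generator $R$ of $\mathcal{N}$ with $L\cdot R<0$, a contradiction.
\end{proof}

\section{Breaking curves: sweeping out subvarieties}

In this section $X$ may be singular. As in the Bend-and-Shatter lemma \cite[Lemma 2.1]{JLR25}, we break off many trees at once by colliding pairs of marked points. The additional task is to impose a condition of codimension $\ell$ at the second point of each pair.

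\begin{lemma}\label{lem:multidegree}
Let $V\subset(\PP^M)^N$ be an irreducible closed subvariety whose projections satisfy $\dim\operatorname{pr}_IV\ge\ell|I|$ for all $I\subset\{1,\dots,N\}$. Then $V$ meets $\Lambda^N$ for every linear space $\Lambda\subset\PP^M$ of codimension $\ell$.
\end{lemma}

\begin{proof}
Let $A_i$ be the hyperplane classes of the factors, and let $c_i\ge0$ be integers with sum $\dim V$. By \cite[Theorem A]{CCLMZ20}, $V\cdot\prod A_i^{c_i}>0$ if and only if $\sum_{i\in I}c_i\le\dim\operatorname{pr}_IV$ for all $I$. Since $I\mapsto\dim\operatorname{pr}_IV$ is submodular, the vector $(\ell,\dots,\ell)$ can be increased to a vector $(c_i)$ with sum $\dim V$ that satisfies these inequalities. Hence $V\cdot\prod A_i^\ell\neq0$.
\end{proof}

\begin{proposition}\label{prop:sweep}
Let $H$ be an ample Cartier divisor on a projective $n$-fold $X$. Let $s$ be a morphism from a smooth projective curve $C$ of genus $g$ to the smooth locus of $X$, and let $\nu_1\ge\dots\ge\nu_n$ be the ordinary Harder--Narasimhan slopes of $s^*T_X$. Suppose that $1\le\ell\le n$ and that the integer $N\ge3$ satisfies
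\[
\nu_{j+1}+\dots+\nu_n\ge(n+\ell-2j)N+n(g+1)\qquad\text{for }0\le j<\ell.
\]
Let $B_x$ be the union of the connected rational curves through $x$ of $H$-degree at most $(H\cdot s_*C)/N$. Then $\dim B_x\ge\ell$ for every $x\in s(C)$.
\end{proposition}

\begin{proof}
Fix distinct points $q_1,\dots,q_N\in C$, and consider the locus in $\Mor(C,X)$ of maps that agree with $s$ at these points. Let $S$ be an irreducible component of this locus through $s$. By \cite[II.1.7]{Kollar},
\[
\dim S\ge\sum_i\nu_i+n(1-g)-nN.
\]
Let $\phi(t)$ be the dimension of the image of $S$ in $X^t$ under evaluation at $t$ general points of $C$. Then $\phi(0)=0$, and $\phi$ is non-decreasing. It is concave because transcendence degree is submodular. A semistable bundle of rank $a$ and slope $\nu$ has at most $a\max(\nu+1,0)$ independent sections. Bounding the tangent space to the fiber through $s$ in this way gives
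\[
\phi(t)\ge\dim S-\sum_i\max(\nu_i-N-t+1,0).
\]
For $0\le j<\ell$ put $t_j=\lceil\nu_{j+1}\rceil+1-N$, which is positive by hypothesis. When $t=t_j$ the terms with $i>j$ vanish, and the others are at most $\nu_i-N-t_j+2$. Thus
\begin{equation}\label{eq:phi}
\phi(t_j)-jt_j\ge\sum_{i>j}\nu_i-(n-j)N+n(1-g)-2j\ge(\ell-j)N.
\end{equation}
Now take $j=\phi(N+1)-\phi(N)$. If $j\ge\ell$, then $\phi(N)\ge\ell N$ by concavity. If $j<\ell$, then $\phi(t)-jt$ is maximal at $t=N$, and \eqref{eq:phi} gives the same inequality. By concavity, $\phi(t)\ge\ell t$ for all $t\le N$.

Embed $X$ in a projective space, and let $\Lambda$ be a linear space of codimension $\ell$ avoiding the points $s(q_i)$. For general $q_1',\dots,q_N'\in C$, apply Lemma \ref{lem:multidegree} to the closure of the image of $S$ under evaluation at these points. We obtain a stable map in the closure of $S$ in $\overline{\mathcal{M}}_{g,2N}(X)$ that sends $q_i$ to $s(q_i)$, sends $q_i'$ into $\Lambda$, and whose domain stabilizes to $(C,(q_i),(q_i'))$. By properness we may specialize each $q'_i$ to $q_i$. The limiting domain contains $N$ disjoint trees of rational curves, the $i$-th of which joins $s(q_i)$ to $\Lambda$. One of them has $H$-degree at most $(H\cdot s_*C)/N$.

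The closed set $\bigcup_iB_{s(q_i)}$ therefore meets a general $\Lambda$, so it has dimension at least $\ell$. Since the $q_i$ were arbitrary, the closed set $\{q\in C:\dim B_{s(q)}\ge\ell\}$ is infinite, and hence equal to $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sweep}]
Write the asserted bound as $b\,(H\cdot C)$. The hypothesis gives $\mu_\ell>0$, so all the denominators in $b$ are positive. Assume first that $H$ is ample and Cartier. There are finitely many curve classes of bounded degree, so it suffices to show that the connected rational curves through $x$ of degree at most $\lfloor b\,(H\cdot C)\rfloor$ sweep out a set of dimension at least $\ell$.

In characteristic $p$, let $s$ be the composition of the normalization of $C$ with the $e$-th Frobenius. For $e\gg0$ we have $\nu_i=p^e\mu_i$, so Proposition \ref{prop:sweep} applies with $N=p^e/b-O(1)$. The degree bound $(H\cdot s_*C)/N$ tends to $b\,(H\cdot C)$, and we conclude because degrees are integers.

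In characteristic $0$, spread out the data together with the Harder--Narasimhan filtration. Its graded pieces remain semistable over a dense open subset of the base. By \cite[Corollary 2.5]{Langer04}, the normalized slopes of all Frobenius pullbacks of a semistable bundle on a curve differ from its slope by $O(1/p)$, with a constant depending only on the rank and the genus. So reduction modulo $p$ lowers each sum $\mu_{j+1}+\dots+\mu_n$ by at most $O(1/p)$. For $p\gg0$ the statement therefore holds on the reductions with the same integer bound $\lfloor b\,(H\cdot C)\rfloor$. It passes to the generic fiber by properness of the stack of stable maps and semicontinuity of fiber dimension.

Finally let $H$ be nef. Choose ample $\mathbb{Q}$-classes $H_i=H+\epsilon_iA_i$, where $\epsilon_i\downarrow0$ and the $A_i$ converge to an ample class. We obtain curves $R_i$ through $x$ with $\dim W_x(R_i)\ge\ell$ and $H_i\cdot(R_i-bC)\le0$. Suppose that $H\cdot(R_i-bC)>0$ for all $i$. Then $A_i\cdot R_i<bA_i\cdot C$, so one numerical class occurs infinitely often among the $R_i$. Passing to the limit gives $H\cdot(R_i-bC)\le0$ for this class, a contradiction.
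\end{proof}

\end{document}
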